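# A Subspace Theorem for periods of 1-motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schmidt–Schlickewei Subspace Theorem holds for the period matrix of every 1-motive over a number field, with exceptional subspaces coming from sub-1-motives. This gives the exact exponent for how small the periods of a de Rham class can be. In particular, the ratio of a real quasi-period to the corresponding period of an elliptic curve over $\mathbb Q$ has irrationality exponent 2. We also deduce that the digits of every irrational real 1-period have superlinear complexity, so that no such number is generated by a finite automaton.

## 1. Introduction

Theorem 3 of Movasati's paper [Mo] says that a non-exact differential of the second kind on an elliptic curve, both defined over $\overline{\mathbb Q}$, has no vanishing period. Statements of this kind go back to Schneider. Their natural setting is that of *1-periods*: integrals of algebraic 1-forms on curves over $\overline{\mathbb Q}$ along chains with algebraic endpoints or, equivalently, periods of 1-motives. We determine how small such integrals can be as the differential varies.

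### 1.1 Previous results

Wüstholz's analytic subgroup theorem [Wü] and the work of Huber and Wüstholz [HW] determine when a 1-period vanishes. Baker's method gives effective lower bounds (see Hirata-Kohno [HK] and Gaudron [Ga]), with exponents far larger than those suggested by Dirichlet's principle.

Sharp exponents have recently been found in special cases.

* OpenAI [OAI] proved that the irrationality exponent $\mu(\pi)$ is 2.
* Liu, Jiang and Zhang [LJZ] proved $\mu(\log a)=2$ for positive rational $a\ne1$.
* G. Chudnovsky [C1] proved $|b_0+\sum_{j\le n} b_j\log a_j|\gg(\max|b_j|)^{-n-\varepsilon}$ for multiplicatively independent positive rationals $a_j$. For algebraic $a_j$ see [C2, A1].
* D. and G. Chudnovsky [CC] obtained the exponent 2 for real periods of CM elliptic curves over $\mathbb Q$. They do not treat quasi-periods.
* Ridout-type theorems for $\pi$, with applications to its digits, appear in [A2, A3].

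### 1.2 The theorem

Let $k$ be a number field. A *place* $v$ is either an embedding $k\to\mathbb C$, with the usual absolute value, or a prime, with $|x|_v=(\mathrm Nv)^{-\operatorname{ord}_vx}$. The product formula then holds without multiplicities.

A 1-motive $M=[u:Y\to G]$ over $k$ is a Galois-equivariant homomorphism from a lattice $Y$ of rank $\rho$ to a semi-abelian variety $G$. Write $G$ as an extension of an abelian variety $A$ of dimension $g$ by a torus $T$ of dimension $t$. The *rank* of $M$ is $r=2g+t+\rho$.

The de Rham cohomology $H_{\rm dR}(M)$ is a $k$-vector space of dimension $r$. For each embedding $v$, integration pairs it with $H_1(M_v,\mathbb Q)$, and the pairing is perfect over $\mathbb C$ ([De, §10.1], [HW]). A sub-1-motive is $[Y'\to G']$, where $Y'\subset Y$ and $G'$ is a semi-abelian subvariety containing $u(Y')$.

Fix an $\mathcal O_k$-lattice $\Lambda\subset H_{\rm dR}(M)$ and $v$-adic norms on all the spaces involved. Put $\|\omega\|=\max_{v\mid\infty}\|\omega\|_v$. Let $\Sigma$ be a finite set of places containing all embeddings.

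* For each embedding $v$, choose a basis $\delta_{v,1},\dots,\delta_{v,r}$ of $H_1(M_v,\mathbb Q)$. Put $\ell_{v,j}(\omega)=|\int_{\delta_{v,j}}\omega|$.
* For each finite $v\in\Sigma$, choose sub-1-motives $M=M_{v,1}\supseteq\dots\supseteq M_{v,r}$ with $\operatorname{rank}M_{v,j}\ge r-j+1$. Put $\ell_{v,j}(\omega)=\|\omega|_{M_{v,j}}\|_v$.

**Theorem 1.** *For every $\varepsilon>0$ there are finitely many nonzero sub-1-motives of $M$ such that all but finitely many solutions $\omega\in\Lambda\setminus\{0\}$ of*
$$\prod_{v\in\Sigma}\prod_{j=1}^r\ell_{v,j}(\omega)\le\|\omega\|^{-\varepsilon}\tag{1}$$
*vanish on one of them.*

### 1.3 Consequences

**Corollary 2 (the exact exponent).** *Let $k=\mathbb Q$. Let $\delta_1,\dots,\delta_s$ be a basis of a subspace $\Delta\subset H_1(M_{\mathbb C},\mathbb Q)$ which is stable under complex conjugation and lies in the homology of no sub-1-motive of smaller rank. Put*
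$$\kappa=\max_{M''}\frac{\operatorname{rank}M''}{\dim\Delta''}-1,$$
*where $M''$ runs over the nonzero quotients of $M$ and $\Delta''$ is the image of $\Delta$. Then for every $\varepsilon>0$,*
$$\max_j\Big|\int_{\delta_j}\omega\Big|\gg\|\omega\|^{-\kappa-\varepsilon}\qquad(0\ne\omega\in\Lambda).$$
*If $s<r$, the exponent $\kappa$ is best possible.*

Other number fields reduce to $\mathbb Q$ by Weil restriction. For a real cycle on a simple abelian variety of dimension $g$ over $\mathbb Q$, the exponent is $2g-1$. The case $g=1$ is the sharp form of Movasati's theorem over $\mathbb Q$.

**Corollary 3.** *Let $\delta\neq0$ be a real or purely imaginary cycle on an elliptic curve $y^2=4x^3-g_2x-g_3$ over $\mathbb Q$. Then $\int_\delta\frac{x\,dx}y\big/\int_\delta\frac{dx}y$ has irrationality exponent 2. So do:*

* *the ratio $E/K$ of complete elliptic integrals, for every rational squared modulus in $(0,1)$;*
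* *$\Gamma(1/4)^4/\pi^2$;*
* *the quotient of Eisenstein series $E_2E_4/E_6$ at every $z\in i\mathbb R_{>0}$ with $j(z)\in\mathbb Q\setminus\{1728\}$.*

**Corollary 4.** *Let $a_1,\dots,a_n$ be multiplicatively independent positive rationals and $\varepsilon>0$. For all integers $b_0,\dots,b_n$, not all zero,*
$$|b_0+b_1\log a_1+\dots+b_n\log a_n|\gg\prod_{j=1}^n\max(1,|b_j|)^{-1-\varepsilon}.$$

**Corollary 5.** *Let $\xi$ be a real irrational number such that $\xi$ or $\pi\xi$ is a 1-period. Let $p(n)$ be the number of distinct blocks of length $n$ in its expansion in an integer base $b\ge2$. Then $p(n)/n\to\infty$. In particular, the expansion is not generated by a finite automaton.*

This covers $\pi$, $1/\pi$, $\log2$ and the perimeter of an ellipse with algebraic axes. For algebraic $\xi$ it is the theorem of Adamczewski and Bugeaud [AB].

To my knowledge these statements are new outside the special cases cited, although for $\xi=\pi$ Corollary 5 may overlap with [A3]. All the bounds are ineffective. Optimality refers to the whole de Rham lattice and need not pass to sublattices. For example, we obtain only $\mu\le3$ for a real period of a non-CM elliptic curve over $\mathbb Q$. For $b_0=0$, Corollary 4 is weaker by a factor $\max|b_j|$ than the Lang–Waldschmidt conjecture [Wa] with fixed $a_j$.

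### 1.4 The method

From [OAI] we take the idea of attaching one additive variable to each of many approximations, with widely separated weights in a simplex. We also take from it the comparison of normal bases in §4 and the truncation of logarithms in §7. Auxiliary additive variables go back to [HK]. The zero estimate follows Faltings's product theorem [Fa] and the positivity proofs of Dyson's lemma [EV, Na]. No result of the recent preprints is assumed.

There are three main new ingredients:

* nested vanishing conditions, which produce the product in (1) (Lemma 9);
* a sampling inequality on semi-abelian varieties, and its counterpart at finite places (§6);
* a zero estimate on vector extensions that is uniform in the differentials (§4).

## 2. Deduction of the corollaries

Up to isogeny, 1-motives form an abelian category on which both realizations are exact [HW]. Thus the classes vanishing on $M'$ form $H_{\rm dR}(M/M')$.

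*Proof of Corollary 2.* Use induction on $r$, and complete the $\delta_j$ to a basis. Classes vanishing on an exceptional sub-1-motive $M'$ are covered by the induction hypothesis for $M/M'$. All but finitely many of the other classes satisfy
$$\Big(\max_{j\le s}\Big|\int_{\delta_j}\omega\Big|\Big)^s\,\|\omega\|^{r-s}\gg\|\omega\|^{-\varepsilon}.$$
For the remaining ones the maximum is nonzero, since otherwise all their multiples would solve (1). This proves the lower bound.

For optimality, choose a basis of $\Delta''$ consisting of eigenvectors of complex conjugation. Each gives only real or only imaginary periods. Dirichlet's principle in $H_{\rm dR}(M'')$ then gives the exponent $\kappa$. ∎

*Proof of Corollary 3.* Take $r=2$ and $s=1$. The ratio $E/K$ is a rational affine transform of such a quotient. For squared modulus $1/2$, Legendre's relation gives $E/K=\frac12+4\pi^2/\Gamma(1/4)^4$.

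For the last assertion, scale $\mathbb Z+z\mathbb Z$ by a real or imaginary number $\omega_1$ so that $g_2,g_3\in\mathbb Q$. Then $E_2E_4/E_6=(2g_2/3g_3)\,\eta_1/\omega_1$, where $\eta_1$ is the quasi-period of $\omega_1$. ∎

*Proof of Corollary 4.* We prove the bound for $(b_1,\dots,b_n)$ in a rational subspace $U$, by induction on $\dim U$. The case $U=0$ is trivial.

Apply Theorem 1 to $[\mathbb Z\to T_U]$, where $T_U$ is the torus with character group $U\cap\mathbb Z^n$ and $1$ maps to the image of $(a_j)$. As period forms take $b_0+\sum b_j\log a_j$ and those $2\pi i\,b_j$ for which the $b_j$ form a chosen coordinate system on $U$.

Every nonzero sub-1-motive contains a nonzero subtorus, so it imposes a nontrivial linear condition on $U$. The induction hypothesis covers these cases. The linear form is nonzero on the finitely many other solutions of (1), by Hermite's theorem. Finally, we may assume $|b_0|\ll\max_{j\ge1}|b_j|$, and then the negation of (1) gives the bound. ∎

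*Proof of Corollary 5.* Write $\varpi\xi=\int_\delta\omega'$ with $\varpi\in\{1,\pi\}$, using a 1-motive $M_1$ over $\mathbb Q$ of minimal rank. One exists by Weil restriction. By minimality, $\omega'$ vanishes on no nonzero sub-1-motive. Write $\varpi=\int_{\delta_0}\omega_0$ with $M_0$ of rank one, namely $[\mathbb Z\to0]$ or the torus $x^2+y^2=1$.

We claim that, for fixed $h$ and $\varepsilon$, the integer solutions of
$$|(x_1+\dots+x_h)\xi-x_0|\le(\max_{j\ge1}|x_j|)^{-\varepsilon},\tag{2}$$
with $x_1,\dots,x_h$ nonzero and composed of primes from a fixed finite set, lie in finitely many proper subspaces of $\mathbb Q^{h+1}$.

Take $M=M_0\oplus M_1^h$ and $\omega=(x_0\omega_0,x_1\omega',\dots,x_h\omega')$. At infinity use $(-\delta_0,\delta,\dots,\delta)$ together with bases of the $h$ copies of $H_1(M_1)$. At each of the given primes $l$, order the copies by decreasing $|x_j|_l$; there are finitely many possible orderings. Use the chain $M\supset M_1^h\supset M_1^{h-1}\supset\cdots$ obtained by dropping the copies in that order, with every term after the first repeated $\operatorname{rank}M_1$ times.

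By the product formula, the left side of (1) is at most a constant times that of (2). A nonzero sub-1-motive has nonzero projection to some factor, so vanishing on it is a nontrivial condition on $(x_j)$. This proves the claim.

We now follow [AB]. Suppose $p(n)\le Cn$ for infinitely many $n$. Then two blocks of length $n$ coincide at positions $e<f\le Cn$, so $(b^f-b^e)\xi$ is within $b^{-f/C}$ of an integer $x_0$. Since $\xi$ is irrational, $f\to\infty$.

By the claim with $h=2$, a fixed nontrivial relation $\alpha_0x_0+\alpha_1b^f+\alpha_2b^e=0$ holds along a subsequence. We may assume that $f-e$ is constant or tends to infinity. If $\alpha_0\ne0$, dividing by $b^f$ and passing to the limit shows that $\xi$ is rational. If $\alpha_0=0$, then $f-e$ is constant, and the claim with $h=1$ again shows that $\xi$ is rational. Both are contradictions.

Automatic sequences have $p(n)=O(n)$ [Co], which gives the last assertion. ∎

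*Remark.* Theorem 1 contains the classical Subspace Theorem [BG, Ch. 7], which is not used in its proof. Take $G=0$, and let $Y$ be the group of linear forms on $k^n$ with coefficients in $\mathcal O_k$. A vector $x\in\mathcal O_k^n$ defines the class $y\mapsto y(x)$. At each place use the given forms multiplied by an integral basis of $\mathcal O_k$, ordered by their size at $x$.

## 3. Set-up of the proof

### 3.1 Exponents

We may replace $k$ by a finite extension. We may also allow sub-1-motives over $\bar k$, since a $k$-rational class vanishing on one vanishes on the sum of its conjugates. So assume $Y=\mathbb Z^\rho$ and $T=\mathbb G_m^t$, and put $n=g+t=\dim G$.

Suppose Theorem 1 is false. There are only countably many sub-1-motives. Hence there is a sequence of solutions with $\|\omega\|\to\infty$, only finitely many of which vanish on any given nonzero sub-1-motive.

Put $c_{v,0}=1$ for $v\mid\infty$ and $c_{v,0}=0$ for finite $v\in\Sigma$, so that $\ell_{v,j}(\omega)\ll\|\omega\|^{c_{v,0}}$. Pass to a subsequence on which all the ratios $\log\ell_{v,j}(\omega)/\log\|\omega\|$ converge in $[-\infty,1]$, and reorder the $\delta_{v,j}$. Increasing the limits slightly, we obtain real numbers with
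$$c_{v,0}\ge c_{v,1}\ge\dots\ge c_{v,r},\qquad \sum_{v\in\Sigma}\sum_{j=1}^rc_{v,j}=-\varepsilon_0<0,\qquad \ell_{v,j}(\omega)\ll\|\omega\|^{c_{v,j}}.\tag{3}$$

For small $\eta>0$ put
$$a_j=e^{-(j-1)\eta-\eta^2}\quad(1\le j\le r),\qquad\theta=e^{-r\eta+\eta^2}.$$
Define affine functions by
$$\varphi_{v,0}(b)=c_{v,0}(1-b),\qquad\varphi_{v,j}(b)=\varphi_{v,j-1}(a_j)+c_{v,j}(a_j-b),\qquad\varphi_v=\varphi_{v,r}.$$
Then $\sum_v\varphi_v(\theta)=-\varepsilon_0\eta+O(\eta^2)$, and $\sum_v\varphi_v$ has slope $-\sum_vc_{v,r}>0$. Fix $\eta$ so small that $\theta<1$ and
$$\sum_{v\in\Sigma}\varphi_v(b)\le-\varepsilon_0\eta/2\qquad(b\le\theta).\tag{4}$$

### 3.2 Parameters

We make three choices, in this order.

1. Choose a large integer $m$. Put $R=e^{\eta m}$ and $K=\lfloor R/m^2\rfloor$.
2. Choose terms $\omega_1,\dots,\omega_m$ of the sequence. They must vanish on none of the finitely many sub-1-motives of Proposition 6, and the numbers $w_i=\log\|\omega_i\|$ must satisfy
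$$w_i>C_m\,w_1\cdots w_{i-1}\qquad(1\le i\le m).\tag{5}$$
3. Choose a large real number $H$. Put
$$N=\lceil mH/R^2\rceil,\quad B=\lceil H/R\rceil,\quad S=H/m^2,\quad D_i=\lceil H/w_i\rceil,\quad D=D_1.$$

Constants in $O(\cdot)$ and $\ll$ are independent of $m$, the $\omega_i$ and $H$. The symbol $C_m$ denotes constants that may depend on $m$, but not on the $\omega_i$ or $H$. We take the constant in (5) so large that $C_mD\le N$ for every other $C_m$ that occurs. Then
$$NR^2\ge mH,\qquad BR=O(H),\qquad N,\ B,\ BK,\ NRK,\ B^2/N,\ mS=O(H/m).$$
Write $a\lesssim b$ for $a\le e^{O(H/m)}b$. This absorbs factors $C_m^D$ and polynomials in $H$.

For $\alpha\in\mathbb N^m$ put $\operatorname{wt}\alpha=\sum w_i\alpha_i/H$. A polynomial in $X=(X_1,\dots,X_m)$ has *weight at most 1* if all its exponents do; its degree is then at most $D$. Let $\nu(a)$ be the number of $\alpha$ with $\operatorname{wt}\alpha\le a$. Then $\nu(a)/\nu(1)\to a^m$ as $H\to\infty$. For a polynomial $Q$ write $Q_\beta=\partial_X^\beta Q/\beta!$.

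### 3.3 The auxiliary group

Let $u^\natural:Y\to G^\natural$ be the universal vector extension of $M$ [De, §10.1]. The kernel $V$ of $G^\natural\to G$, $x\mapsto\bar x$, is a vector group. The space $H_{\rm dR}(M)$ consists of the invariant 1-forms on $G^\natural$, and
$$H_1(M_v,\mathbb Z)=\{(\xi,y)\in\operatorname{Lie}G_v^\natural\times Y:\exp\xi=u^\natural(y)\},\qquad\int_{(\xi,y)}\omega=\omega(\xi).$$
Put $\boldsymbol\omega=(\omega_1,\dots,\omega_m)$ and
$$\mathcal X=(G^\natural\times\mathbb G_a^m)/\{(x,\boldsymbol\omega(x)):x\in V\}.$$
This is an extension of $G$ by $\mathbb G_a^m$. The graph of $\boldsymbol\omega$ maps onto a complement $W\cong\operatorname{Lie}G$ of $\operatorname{Lie}\mathbb G_a^m$. Let $\exp_W$ be the exponential of $\mathcal X$ restricted to $W$, and let $x_y\in\mathcal X(k)$ be the class of $(u^\natural(y),0)$.

Around any point $x$ we use the coordinates $(z,X)\mapsto x+\exp_Wz+X$. The *size* of the monomial $z^sX^\beta$, or of the corresponding derivative, is
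$$|s|/S+\operatorname{wt}(\beta)/\theta.$$
The *index* at $x$ of a section of a line bundle is the least size of a monomial in its Taylor series.

Fix a symmetric very ample line bundle $L$ on $A$, and use the same letter for its pull-backs. Let $\mathcal V(N')$ be the space of sections of $L^{N'}$ on $\mathcal X$ which

* are sums of $T$-eigenvectors with characters in $[0,B]^t$, and
* restrict to polynomials of weight at most 1 on the orbits of $\mathbb G_a^m$.

**Charts.** We have $G^\natural=G\times_A(G^\natural/T)$. Let $0\ne\zeta_0\in H^0(A,L^c)$. Over the affine set $\{\zeta_0\ne0\}$ the $V$-torsor $G^\natural/T\to A$ has a section. This gives a $T$-equivariant rational section $\sigma$ of $G^\natural\to G$. After replacing $\zeta_0$ by a power, $\zeta_0\cdot(x-\sigma(\bar x))$ is regular on $G^\natural$. We call $(\sigma,\zeta_0)$ a *chart*.

A chart gives coordinates $(x,X)\mapsto(\sigma(x),X)$ on an open set $\mathcal U\subset\mathcal X$. If $X_i^\natural$ are the additive coordinates on $G^\natural\times\mathbb G_a^m$, then
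$$\zeta_i:=\zeta_0X_i=\zeta_0X_i^\natural-\omega_i\big(\zeta_0\cdot(x-\sigma(\bar x))\big)\tag{6}$$
is regular on $\mathcal X$. Comparing $\sigma$ with a regular local section near each point shows that every $P\in\mathcal V(N')$ satisfies
$$\zeta_0^DP=\sum_{\operatorname{wt}\alpha\le1}p_\alpha(x)X^\alpha,\qquad p_\alpha\in H^0(G,L^{N'+cD})\text{ with characters in }[0,B]^t.\tag{7}$$

Let $k'$ be $k$ or a non-archimedean completion of $k$. Any open set containing $A(k')$ contains a set $\{\zeta_0\ne0\}$ that still contains $A(k')$: substitute equations of the complement into a norm form. We fix once and for all a chart over $k$ that is defined at all $k$-points, and put $N_1=(t+1)N+cD$.

## 4. The zero estimate

**Proposition 6.** *For large $m$ there are a constant in (5) and a finite set of nonzero sub-1-motives with the following property. If no $\omega_i$ vanishes on any of them and $H$ is large, then no nonzero $P\in\mathcal V(N_1)$ has index at least 1 at all the points $x_y$ with $|y|\le K$.*

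*Proof.* Work over $\mathbb C$ and suppose that $P$ exists. Put $\epsilon=1-e^{-\eta^2/2}$ and $\epsilon'=\epsilon/(n+m)$.

Let $\overline G$ be the standard compactification of $G$ as a $(\mathbb P^1)^t$-bundle over $A$, and fix a very ample class $h$ on it. Put $\mathcal N=L^{2N_1+cD}\otimes\mathcal O(B,\dots,B)$. The line bundles defining $\overline G$ are numerically trivial. Hence $\mathcal N$ is nef and $\mathcal N^n\ll N^gB^t$. For elements of $\mathcal V(2N_1)$, the coefficients in (7) are sections of $\mathcal N$.

**Step 1: derivatives.** For $0\le j\le n+m$, let $\mathfrak a_j$ be the ideal sheaf generated by the derivatives of $P$ of size at most $j\epsilon'$, computed in local frames. We show that it is generated by elements of $\mathcal V(2N_1)$.

For $f\in H^0(A,L^{N_1})$, the product $P(x+x')f(x-x')$ is a section of $L^{2N_1}\boxtimes L^{2N_1}$. Its Taylor coefficients at $x'=0$ lie in $\mathcal V(2N_1)$. As $f$ varies, those of size at most $j\epsilon'$ generate $\mathfrak a_j$, by Leibniz's rule.

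**Step 2: a curve in $\mathcal U$ on which $\mathfrak a_{n+m}$ vanishes lies in a fibre of $\mathcal X\to G$, and some $X_i$ is constant on it.**

Choose a nested sequence of components of the zero sets of the $\mathfrak a_j$, all containing the curve. By dimension, two consecutive ones coincide. So there is a common component $Z$ of the zero sets of some $\mathfrak a_j$ and $\mathfrak a_{j+1}$. Let $q$ be its codimension, and let $\lambda$ be the length of $\mathcal O/\mathfrak a_j$ at its generic point. Let $Z_0$ be the closure of its image in $\overline G$, and put $d=\dim Z_0$.

Consider the normal space to $Z$ at a general point. Call $I\subset\{1,\dots,m\}$ *good* if the vectors $\partial_{X_i}$, $i\in I$, can be completed to a basis of the normal space by vectors of $W$. Call $I$ *vertical* if they form a basis of the image of $\operatorname{Lie}\mathbb G_a^m$. Vertical sets are good. Write $w_I=\prod_{i\in I}w_i$.

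Let $I$ be good, and restrict to the corresponding coordinate slice transversal to $Z$. Derivatives of size at most $\epsilon'$ of elements of $\mathfrak a_j$ vanish on $Z$. Hence the monomials of size at most $\epsilon'$ on the slice are linearly independent modulo $\mathfrak a_j$. Counting them gives
$$\lambda\ge C_m^{-1}H^q/w_I.$$

Let $I_0$ be vertical. By Step 1 and (7), $\mathfrak a_j$ is generated on $\mathcal U$ by sections of the nef bundle $\mathcal N\boxtimes\mathcal O(D_1,\dots,D_m)$ on $\overline G\times(\mathbb P^1)^m$. Intersect $q$ general linear combinations of them, discarding at each stage the components not containing $Z$. Then $Z$ occurs with multiplicity at least $\lambda$.

Intersect further with $h^d$ and with the hyperplane classes of the factors $i\notin I_0$. The projection of $Z$ to $Z_0\times(\mathbb P^1)^{m-|I_0|}$ is dominant and generically finite, and $q=n-d+|I_0|$. Therefore
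$$\lambda\deg Z_0\le C_mH^q/w_{I_0}.$$
Combining the two bounds,
$$\deg Z_0\cdot w_{I_0}\le C_mw_I\qquad(I_0\text{ vertical},\ I\text{ good}).\tag{8}$$

Taking $I=I_0$ gives $\deg Z_0\le C_m$. By (5), the products $w_I$ for distinct sets differ by a factor larger than the constant in (8). So there is only one vertical set $I_0$, which means that $\partial_{X_i}$ is tangent to $Z$ for $i\notin I_0$. Also, no proper subset of $I_0$ is good, so the images of $W$ and $\operatorname{Lie}\mathbb G_a^m$ in the normal space meet trivially. Consequently
$$TZ=(TZ\cap W)\oplus\langle\partial_{X_i}:i\notin I_0\rangle.\tag{9}$$

Suppose $I_0$ is empty. Then $Z$ contains a whole fibre of $\mathcal X\to G$. All the coefficients $p_\alpha$ of $P$ vanish to order greater than $\epsilon'S$ at the corresponding point of $G$. But a nonzero $p_\alpha$ has a divisor of degree $O(N+B)$, which is less than $\epsilon'S$ for large $m$. So there is some $i\in I_0$.

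The form $dX_i^\natural-\omega_i$ descends to an invariant form on $\mathcal X$. By (9) it vanishes on $Z$. Hence it vanishes on the algebraic subgroup $\mathcal X'$ generated by $Z-Z$, which is dominated by a power of $Z$ through an alternating sum. The group $\mathcal X'$ maps onto the subgroup $G'$ generated by the differences of points of $Z_0\cap G$, and the kernel is a vector group. So every loop in $G'$ lifts to $\mathcal X'$. It follows that all periods of $\omega_i$ on $H_1(G')$ are zero. Thus $\omega_i$ vanishes on $[0\to G']$.

The group $G'$ is dominated by $(Z_0\cap G)^{2n}$, so its degree is bounded in terms of $m$. A semi-abelian variety has only finitely many connected subgroups of bounded degree, since they form a countable constructible subset of a Chow variety. We put the nonzero ones in our finite set. Then $G'=0$, so $Z_0$ is a point, and $X_i$ is constant on $Z$ by (9). This proves Step 2.

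We also put in the finite set all $[\mathbb Zy\to0]$ with $y\in\ker u$ and $0<|y|\le2K$. Then two of our points $x_y$ that lie in the same fibre differ in every coordinate $X_i$. In particular the points are distinct, and a curve as in Step 2 contains at most one of them.

**Step 3: positivity.** Let $\Pi\supset\mathbb A^m$ be the projective toric variety of the simplex $\{\alpha\ge0:\sum\alpha_i/D_i\le1\}$. Its polarization $\mathcal O(1)$ has degree $\prod D_i$. The bundle $\mathcal M=\mathcal N\boxtimes\mathcal O(1)$ on $\overline G\times\Pi$ is nef.

Put $S'=\lfloor(1-\epsilon)S\rfloor$ and $D_i'=\lfloor(1-\epsilon)\theta H/w_i\rfloor$. At each $x_y$ consider, in the local coordinates of §3.3, the ideal
$$(z_1^{S'},\dots,z_n^{S'},X_1^{D_1'},\dots,X_m^{D_m'}).$$
It has finite colength, so it is algebraic. Its multiplicity is $S'^n\prod D_i'$. Blow up all these ideals, and let $\mathcal E$ be the exceptional divisor. We claim that $\mathcal M-\mathcal E$ is nef.

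This is clear on contracted curves and on curves missing the points. Let $C$ be a curve through one of the points.

* If $\mathfrak a_{n+m}$ does not vanish on $C$, Step 1 gives a section of $\mathcal M$ which is nonzero on $C$ and has index at least $1-\epsilon$ at every $x_y$. On each branch of $C$ through $x_y$, its order is at least the order of the ideal. So $\mathcal M\cdot C\ge\mathcal E\cdot C$.
* Otherwise $C$ lies in a fibre and contains only one point $x_y$. For an $X_i$ that is nonconstant on $C$, the section $(X_i-X_i(x_y))^{D_i}$ of $\mathcal O(1)$ gives the same inequality.

By Kleiman's theorem [La, §1.4], $(\mathcal M-\mathcal E)^{n+m}\ge0$. That is,
$$(2K+1)^\rho S'^n\prod D_i'\le\binom{n+m}n\,\mathcal N^n\prod D_i.$$
For large $H$ this gives $R^r((1-\epsilon)\theta)^m\le m^{O(1)}$. The left side equals $e^{\eta^2m/2}$, which is a contradiction for large $m$. ∎

The rest of the proof constructs a section that contradicts Proposition 6.

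## 5. Small sections

The group $G$ is the fibre product of the $\mathbb G_m$-torsors of line bundles $L_1,\dots,L_t\in\operatorname{Pic}^0(A)$. On $G$, each $L_l$ has a tautological frame $\mathbf e_l$. With the appropriate sign convention, the sections of $L^{N'}$ on $G$ with character $\chi$ are the products $f\prod\mathbf e_l^{-\chi_l}$ with $f\in H^0(A,L^{N'}\otimes\bigotimes L_l^{\chi_l})$.

Give $L$ and the $L_l$ metrics at all places, coming from integral models at the finite ones [BG, §2.7]. We write $(d_v)$ for families of nonnegative constants that vanish for almost all $v$ and do not depend on the choices in §3.2.

Put $\lambda_v(x)=\sum_l|\log\|\mathbf e_l(x)\|_v|$. The group law is given by isomorphisms of line bundles on the projective variety $A\times A$. Therefore
$$\lambda_v(x+x')\le\lambda_v(x)+\lambda_v(x')+d_v.$$
In particular $\lambda_v(u(y))\le d_v(1+|y|)$, and $\lambda_v(\exp z)\ll1+|z|$ for $v\mid\infty$.

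**Lemma 7.** *There are $\gg N^gB^t$ linearly independent sections $f$ of $L^{(t+1)N}$ on $G$, defined over $k$ and with characters in $[0,B]^t$, such that*
$$\|f(x)\|_v\le e^{B\lambda_v(x)}\quad(v\text{ finite}),\qquad\|f(x)\|_v\lesssim e^{B\lambda_v(x)}\quad(v\mid\infty).$$

*Proof.* Fix $l$. Having enlarged $k$ at the outset, we may write $L_l\cong t_\gamma^*L\otimes L^{-1}$, where $t_\gamma$ is translation by some $\gamma\in A(k)$.

Restrict the isomorphism of the theorem of the cube to $A\times\{\gamma\}\times\{j\gamma\}$. This gives $t_{(j+1)\gamma}^*L\cong t_{j\gamma}^*L\otimes L_l$, and the logarithm of its $v$-adic norm has oscillation at most $d_v$, independently of $j$.

Composing, we get an isomorphism $t_{a\gamma}^*L\cong L\otimes L_l^a$ with oscillation at most $ad_v$. The height of $a\gamma$ is $O(1+a^2)$. So, by the product formula, the logarithmic norms of this isomorphism at the origin have sum $O(1+a^2)$.

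Transport a fixed section of $L$, and rescale it by an element of $k^\times$ using Minkowski's theorem. We obtain a nonzero section $f_{l,a}$ of $L\otimes L_l^a$ whose supremum norm is at most 1 at the finite places and at most $e^{O(1+a^2)}$ at the infinite ones.

Given $\chi\in[0,B]^t$, write each $\chi_l$ as a sum of $N$ integers $a\in[0,\lceil B/N\rceil]$, and multiply all the corresponding $f_{l,a}\mathbf e_l^{-a}$. Multiply further by the monomials of degree $N$ in $g+1$ algebraically independent integral sections of $L$. The resulting sections are linearly independent. The bounds follow because $N(1+B/N)^2=O(H/m)$. ∎

The sections
$$f\,\zeta_0^DX^\alpha=f\,\zeta_0^{D-|\alpha|}\prod_i\zeta_i^{\alpha_i}\qquad(\operatorname{wt}\alpha\le1)$$
are linearly independent elements of $\mathcal V(N_1)$. Their number is $\mathcal D\gg N^gB^t\nu(1)$. Call $P$ *admissible* if it is a linear combination of them with integer coefficients of modulus at most $e^{H/m}$.

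## 6. Construction of the auxiliary section

Let $P_{y,\beta}(z)$ be the coefficient of $X^\beta$ in $P(x_y+\exp_Wz+X)$.

**Proposition 8.** *There is a nonzero admissible $P$ such that*
$$\|P_{y,\beta}(z)\|_v\lesssim e^{\varphi_v(\operatorname{wt}\beta)H}$$
*for all $v\in\Sigma$, all $|y|\le K$, all $\beta$, and all $z$ in a fixed $v$-adic polydisc about $0$.*

### 6.1 Nested conditions

**Lemma 9.** *Let $v\in\Sigma$, and let $Q$ be a polynomial of weight at most 1 over $\mathbb C$ or over a normed $k_v$-algebra. Let $\Xi_1=0,\Xi_2,\dots,\Xi_{r+1}$ be vectors such that the $i$-th coordinate of $\Xi_{j+1}-\Xi_j$ has norm at most $C_me^{c_{v,j}w_i}$. Suppose that*
$$|Q_\beta(0)|\lesssim e^{\varphi_{v,0}(\operatorname{wt}\beta)H}\quad\text{for all }\beta,$$
$$|Q_\beta(\Xi_j)|\lesssim e^{-mH}\quad\text{for }\operatorname{wt}\beta\le a_j,\ 1\le j\le r.$$
*Then $|Q_\beta(\Xi_{r+1})|\lesssim e^{\varphi_v(\operatorname{wt}\beta)H}$ for all $\beta$.*

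*Proof.* Put $b=\operatorname{wt}\beta$; we may assume $b\le1$. We show by induction on $j$ that $|Q_\beta(\Xi_{j+1})|\lesssim e^{\varphi_{v,j}(b)H}$. Use Taylor's formula
$$Q_\beta(\Xi_{j+1})=\sum_{\alpha\ge\beta}\binom\alpha\beta Q_\alpha(\Xi_j)(\Xi_{j+1}-\Xi_j)^{\alpha-\beta}.$$
Terms with $\operatorname{wt}\alpha\le a_j$ are at most $e^{-mH+O(H)}$, which suffices for large $m$. A term with $a=\operatorname{wt}\alpha>a_j$ is
$$\lesssim\exp\big((\varphi_{v,j-1}(a)+c_{v,j}(a-b))H\big).$$
The expression $\varphi_{v,j-1}(a)+c_{v,j}(a-b)$ has slope $c_{v,j}-c_{v,j-1}\le0$ in $a$. So it is at most its value at $a_j$, which is $\varphi_{v,j}(b)$. ∎

For each $v\in\Sigma$ and $1\le j\le r$ we shall specify a system of linear forms in the $\mathcal D$ coefficients of $P$. The forms will have coefficients of $v$-adic size at most $e^{O(H)}$. Their number (for $v\mid\infty$) or their rank (for $v$ finite) will be at most
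$$m^{O(1)}R^{j-1}N^gB^t\nu(a_j)\le m^{O(1)}e^{-\eta^2m}\mathcal D.\tag{10}$$

Granting this, there is a nonzero admissible $P$ at which all these forms have absolute value at most $e^{-mH}$. Indeed, there are more than $e^{H\mathcal D/m}$ integer vectors with entries in $[0,e^{H/m}]$. Their images fall into at most
$$\exp\big(m^{O(1)}e^{-\eta^2m}H\mathcal D\big)$$
boxes of diameter $e^{-mH}$. At finite places this uses the fact that a subspace of $k_v^p$ has an orthonormal basis for the maximum norm. For large $m$ two vectors fall into the same box, and we take their difference.

It remains to specify the systems and to deduce the bound of Proposition 8 at each place.

### 6.2 Archimedean places

Fix an embedding $v$, and let $\Gamma\subset\operatorname{Lie}G_v$ be the kernel of the exponential. Its real span surjects onto $\operatorname{Lie}A_v$ and meets $\operatorname{Lie}T=\mathbb C^t$ in $(i\mathbb R)^t$. Every real linear form is the real part of a complex one. So there are coordinates $\operatorname{Lie}G_v=\mathbb C^g\times\mathbb C^t$ in which $\operatorname{Lie}T=0\times\mathbb C^t$ and $\Gamma$ is a cocompact lattice in $\mathbb C^g\times(i\mathbb R)^t$.

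We use the maximum norm on $\mathbb C^n$. The pull-back of $L$ to $\mathbb C^n$ and its metric are $\Gamma$-periodic. Fix a holomorphic frame $\mathbf e$ of it that is pulled back from $\mathbb C^g$.

**Lemma 10 (sampling).** *There is a constant $C$ with the following property for all $N'\ge1$ and $R\ge C$. Let $f$ be a holomorphic section of $L^{N'}$ on $\mathbb C^n$, and put*
$$\mathcal J=\{s\in\mathbb N^n:\ s_j\le CN'\ (j\le g),\quad s_j\le CN'R\ (j>g)\}.$$
*Let $J$ be the largest modulus of a coefficient of $z^s$ in $f(\gamma+z)/\mathbf e(z)^{N'}$, for $s\in\mathcal J$ and $\gamma\in\Gamma$ with $|\gamma|\le3R$. Then for $|z|\le R$,*
$$\|f(z)\|\le e^{CN'R(1+|z|)}\max\Big(J,\ e^{-N'R^2}\sup_{|z'|\le3R}\|f(z')\|\Big).$$

*Proof.* Write $z_j=x_j+iy_j$. Let $\mathcal B(a)$ be the box defined by $|z_j|\le a$ for $j\le g$ and $|x_j|,|y_j|\le a$ for $j>g$. Put
$$\psi(z)=\sum_{j\le g}|z_j|^2+\sum_{j>g}(y_j^2-x_j^2+3R|x_j|),\qquad\Phi=\|f\|e^{-N'\psi}.$$
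On $\mathcal B(2R)$ we have $0\le\psi\ll R|z|$, and $\psi\ge R^2$ outside the interior of $\mathcal B(R)$. Let $\mu$ be the maximum of $\Phi$ on $\mathcal B(2R)$. It suffices to prove $\mu\le e^{O(N'R)}J$ when all the maximum points are interior to $\mathcal B(R)$.

Choose a maximum point $z^*$ with $\sum_{j>g}|x_j|$ minimal. Suppose $x_j\ne0$ for some $j>g$. As a function of $z_j$, $\Phi$ is then locally the modulus of a holomorphic function. It is therefore locally constant, which contradicts minimality. So $z^*$ lies in the real span of $\Gamma$, and $z^*=\gamma+h^*$ with $\gamma\in\Gamma$ and $|h^*|\le r_0=O(1)$.

Write $h=(h',h'')\in\mathbb C^g\times\mathbb C^t$ and put
$$F(h)=\frac{f(\gamma+h)}{\mathbf e(h)^{N'}}\exp\Big(-N'\psi(\gamma)-2N'\sum_{j\le g}\bar\gamma_jh_j\Big).$$
For $|h|\le2r_0$ we have
$$|F(h)|=\Phi(\gamma+h)\exp\big(N'\chi(h'')+O(N')\big),$$
where $\chi=O(R)$ depends only on $h''$.

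We use the following consequence of Cauchy's inequalities. Let $U\ge1$. Suppose a holomorphic function is bounded by $e^Ua$ on the polydisc of radius $2r_0$ and has modulus at least $a$ somewhere in the polydisc of radius $r_0$. Then it has a Taylor coefficient of order $O(U)$ and modulus at least $e^{-O(U)}a$.

Apply this first in $h'$, with $h''$ fixed at its value in $h^*$ and with $U=O(N')$. The coefficient obtained is a function of $h''$. It is at most $\mu e^{O(N'R)}$ on the polydisc and at least $\mu e^{-O(N'R)}$ at the chosen point. Apply the same fact in $h''$, with $U=O(N'R)$. We find a coefficient of $F$ with exponent in $\mathcal J$ and modulus at least $\mu e^{-O(N'R)}$.

Finally, the exponential factor in $F$ has Taylor coefficients at most $e^{O(N'R)}$, because $\psi(\gamma)\ge0$. Since $\mathcal J$ is closed under decreasing exponents, $\mu\le e^{O(N'R)}J$. ∎

Put $F(z,X)=P(\exp_Wz+X)$. By Lemma 7 and (6), every admissible $P$ satisfies
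$$\|F_\beta(z,X)\|\lesssim\exp\big((1-\operatorname{wt}\beta)H+O(B|z|)\big)\qquad(|z|\le3R,\ |X_i|\le C_me^{w_i}).\tag{11}$$
Take $N'=N_1$ in Lemma 10. For $s\in\mathcal J$, let $Q^s(X)$ be the coefficient of $z^s$ in $F(z,X)/\mathbf e(z)^{N_1}$.

Put $\Omega(\delta)=(\int_\delta\omega_i)_i\in\mathbb C^m$. Rescale the $\delta_{v,j}$ so that their $\mathbb Z$-span contains $H_1(M_v,\mathbb Z)$. The $j$-th system consists of the forms
$$Q^s_\beta\Big(\sum_{l<j}n_l\,\Omega(\delta_{v,l})\Big),\qquad s\in\mathcal J,\quad\operatorname{wt}\beta\le a_j,\quad n_l\in\mathbb Z,\ |n_l|\le C'R,$$
where $C'$ is a sufficiently large fixed constant. Since $|\mathcal J|\ll N^g(NR)^t\ll m^tN^gB^t$, the count (10) holds. By (11) the coefficients of these forms are at most $e^{O(H)}$, and the first hypothesis of Lemma 9 holds.

Apply Lemma 9 to the partial sums of $\Omega(\delta)=\sum n_l\Omega(\delta_{v,l})$, using (3). For our $P$ it gives
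$$|Q_\beta^s(\Omega(\delta))|\lesssim e^{\varphi_v(\operatorname{wt}\beta)H}\qquad\Big(\delta=\sum_{l\le r}n_l\delta_{v,l},\ |n_l|\le C'R\Big).\tag{12}$$

Given $|y|\le K$, choose $\delta=(\xi,y)\in H_1(M_v,\mathbb Z)$ of norm $O(K)$. Let $\bar\xi$ be the image of $\xi$ in $\operatorname{Lie}G_v$. Then $\exp_W\bar\xi=x_y+\Omega(\delta)$. Hence $f(z)=F_\beta(z,-\Omega(\delta))$ satisfies
$$f(\bar\xi+z)=P_{y,\beta}(z),\qquad f(\gamma+z)=F_\beta(z,\Omega(\gamma-\delta))\quad(\gamma\in\Gamma).$$
In Lemma 10, $J$ is bounded by (12), and the other term of the maximum is at most $e^{-mH+O(H)}$ by (11). For $|z|=O(K)$ the prefactor is $e^{O(NRK)}\lesssim1$. This proves Proposition 8 at $v$.

### 6.3 Finite places in $\Sigma$

Write $M_{v,j}=[Y_j\to G_j]$, with invariants $g_j,t_j,\rho_j,n_j,r_j$, and put $M_{v,r+1}=0$. Let $E_j\subset G^\natural$ be the image of the universal vector extension of $M_{v,j}$. It contains $u^\natural(Y_j)$, and restricting a class to $M_{v,j}$ means restricting it to $\operatorname{Lie}E_j$.

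**An adapted chart.** There is a chart $(\sigma_v,\zeta_v)$ over $k_v$, defined at all $k_v$-points, such that $\sigma_v\bmod E_j$ factors through $G/G_j$ for every $j$.

To construct it, let $A_j$ be the image of $G_j$ in $A$. The vector extension $G^\natural/E_j\to G/G_j$ is the pull-back of $G^\natural/(E_j+T)\to A/A_j$. Choose rational sections of the latter successively for $j=1,\dots,r+1$, each lifting the previous one. The lifts form a torsor under a vector group, so they exist over affine open sets. By §3.3 these sets can be chosen to contain all $k_v$-points.

Define $\xi_y(z)\in\operatorname{Lie}G^\natural$, lifting $z$, by
$$\sigma_v(u(y)+\exp z)=u^\natural(y)+\exp\xi_y(z).$$
Since $A(k_v)$ is compact, there is a polydisc, independent of $y$, on which $\xi_y$ is analytic and on which $L$ has a frame along $u(y)+\exp z$ whose norm is uniformly bounded above and below. Scale $z$ so that this is the unit polydisc. For $|y|\le K$, the coefficients of $\xi_y$ are bounded by $C_m$.

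In these frames put $Q^y(z,X)=P(\sigma_v(u(y)+\exp z),X)$. For admissible $P$, all its coefficients are $\lesssim1$, by Lemma 7 and (6). Moreover
$$P_{y,\beta}(z)=Q^y_\beta\big(z,\boldsymbol\omega(\xi_y(z))\big).$$

**The systems.** Choose projections $\pi_j$ of $\operatorname{Lie}G^\natural$ with kernel $\operatorname{Lie}E_j$, so that $\pi_1=0$ and $\pi_{r+1}=1$. Put $\Xi_j=\boldsymbol\omega(\pi_j\xi_y(z))$. The image of $\pi_{j+1}-\pi_j$ lies in $\operatorname{Lie}E_j$. So by (3) the differences $\Xi_{j+1}-\Xi_j$ satisfy the bounds of Lemma 9.

The $j$-th system consists of the Taylor coefficients of order less than $mH$ of
$$Q_\beta^y(z,\Xi_j),\qquad|y|\le K,\quad\operatorname{wt}\beta\le a_j.$$
Suppose these are at most $e^{-mH}$. Then Lemma 9 applies in the algebra of power series with norm $|\sum b_sz^s|=\max|b_s|_ve^{-|s|}$. It gives Proposition 8 on the polydisc of radius $1/e$.

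**Their rank.** Fix $j$, $\beta$, and a class of $y$ modulo $Y_j$. By the choice of $\sigma_v$, the vector $\Xi_j$ depends only on this class and on $z\bmod\operatorname{Lie}G_j$. So it is a formal function along the coset $u(y)+G_j$, pulled back from $G/G_j$.

Using (7) for the new chart, consider
$$\sum_\alpha\binom\alpha\beta p_\alpha(x)\,\Xi_j^{\alpha-\beta}.$$
This is a section of $L^{O(N)}$ on the formal neighbourhood of the coset. If it vanishes to order $\lceil mH\rceil$ along the coset, then all the forms belonging to this class and this $\beta$ vanish.

Impose that vanishing one transversal order at a time. There are $O((mH)^{n-n_j})$ transversal monomials. Each leading coefficient is a section on the coset, and its characters under the maximal torus of $G_j$ are restrictions of characters in $[0,B]^t$. By Riemann–Roch on the abelian quotient of $G_j$, such sections form a space of dimension $O(N^{g_j}B^{t_j})$.

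There are $O(K^{\rho-\rho_j})$ classes. For each $\beta$ the rank is therefore
$$\ll K^{\rho-\rho_j}(mH)^{n-n_j}N^{g_j}B^{t_j}\le m^{O(1)}R^{r-r_j}N^gB^t.$$
Since $r-r_j\le j-1$, this gives (10). Proposition 8 is proved. ∎

## 7. End of the proof

We show that the section $P$ of Proposition 8 has index at least 1 at each $x_y$ with $|y|\le K$.

Fix local parameters $\tau=(\tau_1,\dots,\tau_n)$ at $0\in G$. Fix also a rational section of $G^\natural\to G$ that is regular at $0$ and passes through $0$. Together they give an algebraic power series map $\iota(\tau)$ into $G^\natural$.

By Eisenstein's theorem there are open $v$-adic polydiscs $\mathbb D_v$, of radius $e^{-d_v}$, with the following properties.

* The map $\iota$ converges and is bounded on $\mathbb D_v$. It is integral for almost all $v$.
* For finite $v$, the forms $\iota^*\omega$ with $\omega\in\Lambda$ are bounded by $e^{d_v}$ on $\mathbb D_v$.
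* On the image of $\mathbb D_v$ in $A$, translated by any point of $A(k)$, the bundle $L$ has a frame with norm between $e^{-d_v}$ and $e^{d_v}$.

For the last property, use an integral model at almost all places and the compactness of $A(k_v)$ at the others.

Let $\Theta_i(\tau)$ be the primitive of $\iota^*\omega_i$ that vanishes at $0$. After an invertible change of variables $z=z(\tau)$, which preserves the index,
$$P(x_y+\exp_Wz+X)=P\big(u^\natural(y)+\iota(\tau),\ \Theta(\tau)+X\big).\tag{13}$$

Suppose the index is less than 1. Choose a monomial $\tau^sX^\beta$ of least size with nonzero coefficient $\varkappa$. Then $|s|<S$ and $\operatorname{wt}\beta<\theta$. By minimality, $\varkappa$ is a well-defined $k$-rational element of the fibre of $L^{N_1}$ at $u(y)$, independent of the frame. The image of $u(y)$ in $A$ has height $O(K^2)$, so the product formula gives
$$\sum_v\log\|\varkappa\|_v\ge-O(NK^2)\ge-O(H/m).\tag{14}$$

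For $v\in\Sigma$, Proposition 8 and Cauchy's inequality give
$$\log\|\varkappa\|_v\le\varphi_v(\operatorname{wt}\beta)H+O(H/m).\tag{15}$$

For $v\notin\Sigma$, put $T_i=Sw_i/(\theta H)$. The terms of $\Theta_i$ of degree greater than $T_i$ have size greater than that of $X_i$. Deleting them in (13) therefore does not change $\varkappa$. Put
$$\Delta_i=\operatorname{lcm}(1,\dots,\lfloor T_i\rfloor)\le e^{O(T_i)}.$$
The truncated primitive is bounded on $\mathbb D_v$ by $e^{d_v}|\Delta_i|_v^{-1}$.

Apply Cauchy's inequality on $\mathbb D_v\times\{|X|_v\le1\}$, using Lemma 7 and (6). We get
$$\log\|\varkappa\|_v\le d_v(S+N+BK)+d_v'D+\sum_{i=1}^m\frac H{w_i}\log|\Delta_i|_v^{-1}.$$
Here $d'_v$ bounds the logarithmic norms of the fixed sections in (6) on the finitely many discs involved, so $\sum_vd_v'\le C_m$. Since $\sum_i(H/w_i)\log\Delta_i\ll mS$, we obtain
$$\sum_{v\notin\Sigma}\log\|\varkappa\|_v\le O(H/m).\tag{16}$$

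Now (4) and (14)–(16) give $\varepsilon_0\eta H/2\le O(H/m)$, which is false for large $m$. So $P$ has index at least 1 at every $x_y$ with $|y|\le K$. This contradicts Proposition 6 and proves Theorem 1. ∎
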